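\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate,1]{label={\rm(\roman*)}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ga}{\alpha}
\newcommand{\go}{\omega}
\newcommand{\ol}{\overline}
\newcommand{\Alb}{\mathrm{Alb}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\Psef}{\mathrm{Psef}}

\title{On the dual K\"ahler cone and the existence of polarizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
H.-Y.~Lin proved that the Albanese torus of a compact K\"ahler manifold $X$ is projective whenever some rational class $\ga$ is interior to the dual K\"ahler cone of $X$. We reprove this in a few lines, by checking that $(a,b) \mapsto \int_X \ga \wedge a \wedge b$ satisfies the Riemann bilinear relations on $H^1(X,\bQ)$. A second, independent argument shows that $X$ itself is projective. This contains Lin's theorems on Ricci-flat manifolds and on threefolds, and solves the Oguiso--Peternell problem on the dual K\"ahler cone in every dimension.
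\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The dual Kodaira conditions}

By Kodaira's theorem~\cite{Kod}, a compact K\"ahler manifold $X$ is projective as soon as its K\"ahler cone $\cK(X) \subset H^{1,1}(X,\bR)$ has a rational point. Put $n = \dim X$ and let
$$\cK(X)^\vee := \left\{ \ga \in H^{n-1,n-1}(X,\bR) \ \middle|\ \ga \cdot \go \ge 0 \text{ for all } \go \in \cK(X) \right\}$$
be the \emph{dual K\"ahler cone}. The dual $\Psef(X)^\vee$ of the pseudoeffective cone is defined in the same way. In Lin's terminology~\cite{Lin}, the \emph{dual Kodaira condition (K)} asks for a rational class in the interior $\Int(\cK(X)^\vee)$, taken in $H^{n-1,n-1}(X,\bR)$. The stronger \emph{condition (P)} asks for one in $\Int(\Psef(X)^\vee)$.

\begin{prob}[{Oguiso--Peternell~\cite[Problem~0.1]{OP04}}]\label{prob-OP}
What does condition (K) imply about the algebraic dimension $a(X)$?
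\end{prob}

For surfaces it implies projectivity, by work of Huybrechts~\cite{Huy} and of Oguiso and Peternell~\cite{OP00}. For threefolds other than the simple non-Kummer ones, Oguiso and Peternell obtained $a(X) \ge 2$ when the rational class comes from an effective curve~\cite[Theorem~0.2]{OP04}.

\subsection{Main results}

Our first purpose is to give a short proof of the main theorem of~\cite{Lin}.

\begin{thm}[{Lin~\cite[Theorem~1.4]{Lin}}]\label{thm-alb}
The Albanese torus of a compact K\"ahler manifold satisfying condition (K) is projective.
\end{thm}

The only earlier proof we know is Lin's. It reduces to the case of a torus and proceeds by induction on the dimension. Simple tori are treated with the Fourier transform, Pontryagin products, Poincar\'e's formula and a signature computation. The induction step produces a multi-section of a torus fibration by means of Deligne cohomology, and ends with Campana's algebraicity criterion. The proof in Section~\ref{sec-alb} needs none of these steps. Its only ingredients are the Hodge decomposition and the Riemann bilinear relations.

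Lin also proved that (K) implies projectivity when $c_1(X) = 0$ in $H^2(X,\bR)$. For threefolds other than the simple non-Kummer ones, he showed that (P) implies projectivity and that (K) implies $a(X) \ge 2$; see~\cite[Theorems~1.6--1.8]{Lin}. All three results are contained in the next theorem, which we prove without any classification.

\begin{thm}\label{thm-proj}
For a compact K\"ahler manifold $X$, the following are equivalent:
\begin{enumerate}
\item $X$ is projective;
\item $X$ satisfies condition (P);
\item $X$ satisfies condition (K).
\end{enumerate}
\end{thm}

As far as we know, Theorem~\ref{thm-proj} is new. It answers Problem~\ref{prob-OP} and proves~\cite[Conjecture~1.13]{Lin}. It also shows that the non-algebraic threefolds satisfying (K) envisaged in~\cite[Section~3]{OP04} do not exist.

\subsection{Outline of the proofs and relation to earlier work}

If $h$ is an ample class, then the form $\int_X h^{n-1} \wedge a \wedge b$ polarizes $H^1(X,\bQ)$. This is the classical reason why the Picard and Albanese tori of a projective manifold are algebraic; \emph{cf.}~\cite[Chapter~7]{Voi02}. To prove Theorem~\ref{thm-alb}, we observe that any rational $\ga \in \Int(\cK(X)^\vee)$ can take the place of $h^{n-1}$, because $i\eta \wedge \bar\eta$ defines a non-zero nef class for each holomorphic $1$-form $\eta \ne 0$. Nef classes coming from the Albanese torus already occur in~\cite[Section~5]{Lin}, where they serve for the reduction to tori.

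The proof of Theorem~\ref{thm-proj} has two steps. First we write any $\ga \in \Int(\cK(X)^\vee)$ as a positive combination of classes $\go^{\dim Y - 1}[Y]$, where the $Y$ are subvarieties of $X$ and $\go$ is a \emph{single} K\"ahler class. This refines the description of $\cK(X)^\vee$ by Demailly and P\u{a}un~\cite[Corollary~0.3]{DP}, and it relies on their characterization of the K\"ahler cone. We find $\go$ by maximizing a function on the nef cone. The idea of maximizing the volume against a curve class is due to Xiao~\cite{Xiao} and Lehmann--Xiao~\cite{LX}. Their maximizer may lie on the boundary of the cone; we keep ours inside by adding a logarithmic barrier for each subvariety, as is customary in convex optimization.

Next we use the Hodge--Riemann relations to show that $\go$ is killed by every infinitesimal symmetry of $\ga$ and of the intersection forms of the subvarieties. When $\ga$ is rational, the classes with this property span a rational subspace of type $(1,1)$, and Kodaira's theorem applies. This use of symmetries comes from the theory of Mumford--Tate groups, and is akin to the argument of Deligne presented in~\cite{Voi04}.

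\subsection{Organization of the article}

After the preliminaries of Section~\ref{sec-prelim}, Theorem~\ref{thm-alb} is proved in Section~\ref{sec-alb}. A reader interested only in that theorem can stop there. Sections~\ref{sec-dec} and~\ref{sec-rat} carry out the two steps above, and Section~\ref{sec-proof} deduces Theorem~\ref{thm-proj}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Conventions and terminology}

Throughout, $X$ is a connected compact K\"ahler manifold of dimension $n \ge 1$. We write $\ga \cdot v = \int_X \ga \wedge v$ for classes of degrees $2n-2$ and $2$, and $H^{1,1}(X,\bQ) = H^{1,1}(X,\bR) \cap H^2(X,\bQ)$. A class is \emph{nef} if it lies in $\ol{\cK(X)}$. Every $\ga \in \Int(\cK(X)^\vee)$ satisfies
\begin{equation}\label{eq-pos}
\ga \cdot u > 0 \quad \text{for all nef classes } u \ne 0.
\end{equation}
Indeed, by Poincar\'e duality such a $u$ defines a non-zero linear form on $H^{n-1,n-1}(X,\bR)$. This form is non-negative on $\cK(X)^\vee$, so it cannot vanish at an interior point.

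\subsection{The Riemann bilinear relations}

\begin{thm}[{Riemann; see~\cite[Theorem~4.2.1]{BL}}]\label{thm-Riemann}
A complex torus $\bC^g/\Pi\bZ^{2g}$ is projective if and only if there is an alternating matrix $M \in M_{2g}(\bQ)$ such that $\Pi M \Pi^t = 0$ and the Hermitian matrix $i\,\Pi M \ol{\Pi}{}^t$ is positive definite.
\end{thm}

The two relations force $M$ to be invertible. In~\cite{BL} they are written in terms of an integral multiple of $M^{-1}$.

\section{Projectivity of the Albanese torus}\label{sec-alb}

\begin{proof}[Proof of Theorem~\ref{thm-alb}]
Let $\ga \in \Int(\cK(X)^\vee)$ be rational. Consider the alternating form
$$Q(a,b) := \int_X \ga \wedge a \wedge b$$
on $H^1(X,\bC)$. It takes rational values on $H^1(X,\bQ)$. Since $\ga$ has type $(n-1,n-1)$, it vanishes on $H^{1,0}(X) \times H^{1,0}(X)$.

Let $\eta \ne 0$ be a holomorphic $1$-form and let $\go$ be a K\"ahler form. The real $(1,1)$-form $i\eta \wedge \bar\eta$ is closed and semi-positive. Its class is nef, because $i\eta \wedge \bar\eta + \varepsilon\go$ is a K\"ahler form for all $\varepsilon > 0$. Its class is non-zero, because $\int_X i\eta \wedge \bar\eta \wedge \go^{n-1} > 0$. Hence~\eqref{eq-pos} gives
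$$i\,Q(\eta,\bar\eta) = \ga \cdot [i\eta \wedge \bar\eta] > 0.$$

These properties of $Q$ are the Riemann relations for $\Alb(X)$. Indeed, choose bases $\eta_1,\ldots,\eta_g$ of $H^0(X,\Omega^1_X)$ and $e_1,\ldots,e_{2g}$ of $H^1(X,\bZ)$, and write $[\eta_j] = \sum_k \Pi_{jk}e_k$. Then $\Alb(X) = \bC^g/\Pi\bZ^{2g}$ by definition, and the rational alternating matrix $M := (Q(e_k,e_l))$ satisfies
$$\Pi M \Pi^t = \big(Q(\eta_j,\eta_k)\big) = 0, \qquad i\,\Pi M \ol{\Pi}{}^t = \big(i\,Q(\eta_j,\bar\eta_k)\big) > 0.$$
So $\Alb(X)$ is projective by Theorem~\ref{thm-Riemann}.
\end{proof}

\section{Interior points of the dual K\"ahler cone}\label{sec-dec}

We now turn to Theorem~\ref{thm-proj}. By a \emph{subvariety} we mean an irreducible closed analytic subset of positive dimension. The integral homology of $X$ is countable, so we can fix a sequence of subvarieties
$$Y_1 = X,\ Y_2,\ Y_3,\ \ldots,$$
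possibly with repetitions, such that every subvariety of $X$ has the same homology class as some $Y_j$. Put $d_j := \dim Y_j$. This section establishes the following decomposition, in which rationality plays no role.

\begin{pro}\label{pro-dec}
For every $\ga \in \Int(\cK(X)^\vee)$, there are a K\"ahler class $\go$ and real numbers $c_j > 0$ such that
\begin{equation}\label{eq-dec}
\ga \cdot v = \sum_{j \ge 1} c_j \int_{Y_j} v\,\go^{d_j-1} \quad \text{for all } v \in H^2(X,\bR),
\end{equation}
the series being absolutely convergent.
\end{pro}

On a subvariety $Y$ of dimension $d$, the number $\int_Y u_1 \cdots u_d$ is positive when the $u_k$ are K\"ahler classes, hence non-negative when they are nef. Besides this fact, we need the following theorem.

\begin{thm}[{Demailly--P\u{a}un~\cite[Theorem~0.1]{DP}}]\label{thm-DP}
Let $\cP$ be the set of classes $u \in H^{1,1}(X,\bR)$ with $\int_Y u^{\dim Y} > 0$ for all subvarieties $Y \subset X$. Then $\cK(X)$ is a connected component of $\cP$. In particular, every nef class in $\cP$ is K\"ahler.
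\end{thm}

\begin{proof}[Proof of Proposition~\ref{pro-dec}]
By~\eqref{eq-pos}, the set of nef classes $u$ with $\ga \cdot u \le 1$ is compact. After scaling up a K\"ahler class $\go_0$, we may assume that $\go_0 - u$ is nef for all $u$ in this set. Then $(1 + \ga \cdot u)\go_0 - u$ is nef for every nef class $u$. It follows that on the nef cone
$$0 \le P_j(u) := \frac{\int_{Y_j} u^{d_j}}{\int_{Y_j} \go_0^{d_j}} \le (1 + \ga \cdot u)^n.$$
We can therefore define $F \colon \ol{\cK(X)} \to \bR \cup \{-\infty\}$ by
$$F(u) := \sum_{j \ge 1} 2^{-j} \log P_j(u) - \ga \cdot u.$$

We claim that $F$ attains its maximum at a K\"ahler class. Write
$$F(u) = n\log(1 + \ga \cdot u) - \ga \cdot u + \sum_{j \ge 1} 2^{-j} \log \frac{P_j(u)}{(1 + \ga \cdot u)^n}.$$
The terms of the last series are non-positive and upper semi-continuous. So $F$ is upper semi-continuous, and $F(u) \to -\infty$ as $\ga \cdot u \to \infty$. Thus $F$ attains its maximum at some nef class $\go$. Since $F(\go) \ge F(\go_0) = -\ga \cdot \go_0 > -\infty$, we have $P_j(\go) > 0$ for all $j$. By Theorem~\ref{thm-DP}, $\go$ is K\"ahler.

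It remains to differentiate $F$ at $\go$. Let $v \in H^{1,1}(X,\bR)$ be so small that $\go \pm v$ are K\"ahler. For $|t| \le 1/2$, the classes $\go_t := \go + tv$ and $2\go_t \pm v$ are K\"ahler, whence
$$\left| \frac{d}{dt} \log P_j(\go_t) \right| = d_j \, \frac{\big| \int_{Y_j} v\,\go_t^{d_j-1} \big|}{\int_{Y_j} \go_t^{d_j}} \le 2n.$$
So the series defining $F(\go_t)$ may be differentiated term by term. The derivative vanishes at $t = 0$, which is~\eqref{eq-dec} with
$$c_j := \frac{2^{-j} d_j}{\int_{Y_j} \go^{d_j}}.$$
By scaling, \eqref{eq-dec} holds for all $v \in H^{1,1}(X,\bR)$. The components of type $(2,0)$ and $(0,2)$ of a class in $H^2(X,\bR)$ contribute to neither side, so it holds in general.
\end{proof}

\section{Rational interior points}\label{sec-rat}

We keep the subvarieties $Y_j$ of Section~\ref{sec-dec} and bring in the rationality of $\ga$.

\begin{pro}\label{pro-rat}
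Let $\ga$ and $\go$ be as in Proposition~\ref{pro-dec}. If $\ga$ is rational, then $\go$ lies in the real span of $H^{1,1}(X,\bQ)$.
\end{pro}

We first recall the Hodge--Riemann relations in degree $2$, in a form which allows singularities. For $\xi \in H^2(X,\bR)$, define the real class
$$\xi^* := \xi^{2,0} - \xi^{1,1} + \xi^{0,2}.$$

\begin{lem}\label{lem-HR}
Let $\go$ be a K\"ahler class on $X$ and $Y \subset X$ a subvariety of dimension $d \ge 2$. If $\xi \in H^2(X,\bR)$ satisfies $\int_Y \xi\,\go^{d-1} = 0$, then
$$\int_Y \xi\,\xi^*\,\go^{d-2} \ge 0.$$
When $Y = X$, equality holds only for $\xi = 0$.
\end{lem}

\begin{proof}
For $Y = X$, these are the usual Hodge--Riemann relations for the primitive class $\xi$; see~\cite[Section~6.3.2]{Voi02}. In general, represent $\xi^{2,0}$ by a holomorphic form $\sigma$ and put $\theta := \xi^{1,1}$. Comparing types gives $\int_Y \theta\,\go^{d-1} = 0$ and
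$$\int_Y \xi\,\xi^*\,\go^{d-2} = 2\int_Y \sigma\,\bar\sigma\,\go^{d-2} - \int_Y \theta^2\go^{d-2}.$$
Once $\go$ is represented by a K\"ahler form, the first integrand on the right is pointwise non-negative on the smooth locus of $Y$. The second integral is non-positive by the Hodge index inequality
$$\Big(\int_Y \theta^2\go^{d-2}\Big)\Big(\int_Y \go^d\Big) \le \Big(\int_Y \theta\,\go^{d-1}\Big)^2.$$
To obtain this inequality on a singular $Y$, take a desingularization $\nu \colon \tilde{Y} \to Y$ carrying a K\"ahler class $\kappa$. Apply the smooth case to $\nu^*\theta$ and the K\"ahler class $\nu^*\go + \varepsilon\kappa$, and let $\varepsilon \to 0^+$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro-rat}]
The case $n = 1$ is trivial, so let $n \ge 2$. Denote by $\fg$ the vector space of endomorphisms $A$ of $H^2(X,\bR)$ such that
\begin{equation}\label{eq-g}
\ga \cdot Av = 0 \quad \text{and} \quad \int_{Y_j} (Av)\,v^{d_j-1} = 0
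\end{equation}
for all $v \in H^2(X,\bR)$ and all $j$. Set
$$W := \bigcap_{A \in \fg} \ker A.$$
It suffices to show that $W$ is spanned by rational classes, lies in $H^{1,1}(X,\bR)$, and contains $\go$.

By continuity, it is enough to impose~\eqref{eq-g} for rational $v$. As $\ga$ and the classes $[Y_j]$ are rational, these are linear equations in $A$ with rational coefficients. Hence $\fg$ is spanned by rational endomorphisms, and $W$ is spanned by rational classes.

Let $J$ be the operator on $H^\bullet(X,\bC)$ which multiplies $H^{p,q}(X)$ by $i(p-q)$. It is real, it is a derivation for the cup product, and classes in its image have no component of type $(p,p)$. So for every $v \in H^2(X,\bR)$,
$$\ga \cdot Jv = 0 \quad \text{and} \quad d_j\int_{Y_j} (Jv)\,v^{d_j-1} = \int_{Y_j} J(v^{d_j}) = 0.$$
Thus the restriction of $J$ to $H^2(X,\bR)$ belongs to $\fg$. Its kernel is $H^{1,1}(X,\bR)$, so $W \subset H^{1,1}(X,\bR)$.

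Finally, let $A \in \fg$ and $\xi := A\go$. In the second equation of~\eqref{eq-g}, take $v = \go + t\xi^*$. The coefficients of $1$ and $t$ give
$$\int_{Y_j} \xi\,\go^{d_j-1} = 0 \quad \text{and} \quad \int_{Y_j} A(\xi^*)\,\go^{d_j-1} = -(d_j-1)\int_{Y_j} \xi\,\xi^*\,\go^{d_j-2},$$
where the last expression means $0$ if $d_j = 1$. The first equation of~\eqref{eq-g}, together with~\eqref{eq-dec}, now yields
$$0 = -\ga \cdot A(\xi^*) = \sum_{j \,:\, d_j \ge 2} c_j(d_j-1)\int_{Y_j} \xi\,\xi^*\,\go^{d_j-2}.$$
All terms of this sum are non-negative by Lemma~\ref{lem-HR}. So the term for $Y_1 = X$ vanishes, and the same lemma gives $\xi = 0$. Hence $\go \in W$.
\end{proof}

\section{Proof of Theorem~\ref{thm-proj}}\label{sec-proof}

\begin{proof}[Proof of Theorem~\ref{thm-proj}]
Suppose that $X$ is projective, with ample class $h$. A non-zero pseudoeffective class $u$ contains a non-zero closed positive current, whose mass is $h^{n-1} \cdot u > 0$. Since $\Psef(X)$ is a closed cone, the rational class $h^{n-1}$ is interior to $\Psef(X)^\vee$. So (i) implies (ii). The inclusion $\cK(X) \subset \Psef(X)$ shows that (ii) implies (iii). Both implications are noted in~\cite[Section~1.1]{Lin}.

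Suppose now that $\Int(\cK(X)^\vee)$ has a rational point. By Propositions~\ref{pro-dec} and~\ref{pro-rat}, the real span of $H^{1,1}(X,\bQ)$ meets $\cK(X)$. Rational classes are dense in this span, and $\cK(X)$ is open in $H^{1,1}(X,\bR)$. Therefore $X$ has a rational K\"ahler class, and it is projective by Kodaira's theorem.
\end{proof}

\begin{thebibliography}{Huy99}

\bibitem[BL04]{BL}
C.~Birkenhake and H.~Lange, \emph{Complex abelian varieties}, 2nd ed., Grundlehren Math. Wiss., vol.~302, Springer, Berlin, 2004.

\bibitem[DP04]{DP}
J.-P.~Demailly and M.~P\u{a}un, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. (2) \textbf{159} (2004), 1247--1274.

\bibitem[Huy99]{Huy}
D.~Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. \textbf{135} (1999), 63--113; erratum, ibid. \textbf{152} (2003), 209--212.

\bibitem[Kod54]{Kod}
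K.~Kodaira, \emph{On K\"ahler varieties of restricted type (an intrinsic characterization of algebraic varieties)}, Ann. of Math. (2) \textbf{60} (1954), 28--48.

\bibitem[LX16]{LX}
B.~Lehmann and J.~Xiao, \emph{Convexity and Zariski decomposition structure}, Geom. Funct. Anal. \textbf{26} (2016); arXiv:1507.04316.

\bibitem[Lin24]{Lin}
H.-Y.~Lin, \emph{On the dual positive cones and the algebraicity of compact K\"ahler manifolds}, \'Epijournal G\'eom. Alg\'ebrique, special volume in honour of C.~Voisin (2024), Article~13; arXiv:2001.10654.

\bibitem[OP00]{OP00}
K.~Oguiso and T.~Peternell, \emph{Projectivity via the dual K\"ahler cone---Huybrechts' criterion}, Asian J. Math. \textbf{4} (2000), 213--220.

\bibitem[OP04]{OP04}
K.~Oguiso and T.~Peternell, \emph{The dual K\"ahler cone of compact K\"ahler threefolds}, Comm. Anal. Geom. \textbf{12} (2004); arXiv:math/0107224.

\bibitem[Voi02]{Voi02}
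C.~Voisin, \emph{Hodge theory and complex algebraic geometry~I}, Cambridge Stud. Adv. Math., vol.~76, Cambridge Univ. Press, Cambridge, 2002.

\bibitem[Voi04]{Voi04}
C.~Voisin, \emph{On the homotopy types of compact K\"ahler and complex projective manifolds}, Invent. Math. \textbf{157} (2004), 329--343.

\bibitem[Xia17]{Xiao}
J.~Xiao, \emph{Characterizing volume via cone duality}, Math. Ann. \textbf{369} (2017); arXiv:1502.06450.

\end{thebibliography}

\end{document}
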